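# Nonlinear internal waves in an ergodic setting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear inviscid Boussinesq equations in a two-dimensional aquarium with smooth curved walls, forced periodically with small amplitude. Let $\lambda_0$ be a frequency above half the buoyancy frequency at which the chess billiard has Diophantine rotation number. We prove that for most forcing frequencies near $\lambda_0$ there is an exact time-periodic solution of the size of the forcing. This is a nonlinear counterpart of Li's theorem that the linear response is bounded. The proof is a Nash–Moser iteration in coordinates in which the aquarium is a disk and the rays of the unknown wave are straight.

## 1. Introduction

A fluid whose density increases with depth carries internal waves. In a closed container they are governed by a ray dynamics that depends on the frequency. When the rays converge to an attractor, a periodic force builds up a singular profile [CS, DWZ]. When the rays have a Diophantine rotation number, Li [Li] proved that the response stays bounded.

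Both results concern the linearized equations. For the fluid itself the second regime is delicate. The wave bends its own rays, an arbitrarily small bending can create an attractor, and every correction to the linear solution loses derivatives through small divisors. We show that the regular response nevertheless survives.

Let $\Omega\subset\mathbb R^2$ be bounded and simply connected with $C^\infty$ boundary, and let $x_2$ be the vertical coordinate. We allow two kinds of forcing.

- The walls may move. We fix domains $\Omega_\sigma=\{\varrho(\cdot,\sigma)<0\}$ of constant area, where $\varrho$ is a smooth defining function and $\Omega_0=\Omega$.
- Gravity may be modulated by a potential $V\in C^\infty(\mathbb R^2)$. For example, $V=x_1$ describes a tank shaken horizontally.

The velocity $v$, buoyancy $B$ and pressure $p$ satisfy
$$
\begin{gathered}
\partial_tv+v\cdot\nabla v+\nabla p=B\nabla\Phi,\qquad \partial_tB+v\cdot\nabla B=0,\qquad \operatorname{div}v=0\quad\text{in }\Omega_{\epsilon\cos\lambda t},\\
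\Phi=x_2+\epsilon V(x)\cos\lambda t,\qquad (\partial_t+v\cdot\nabla)\,\varrho(x,\epsilon\cos\lambda t)=0\quad\text{on the boundary}.
\end{gathered}\tag{1.1}
$$
The state of rest is $v=0$, $B=x_2$. Put $\nabla^\perp=(\partial_{x_2},-\partial_{x_1})$. To first order the fluid is displaced by $\epsilon\nabla^\perp u$, where
$$
(\partial_t^2\Delta+\partial_{x_1}^2)u=\partial_{x_1}V\,\cos\lambda t .
$$
For fixed walls this is the equation of [Li] and [DWZ], with an arbitrary smooth forcing profile and with the two coordinates interchanged. Its time-harmonic solutions $u_0\cos\lambda_0t$ are given by
$$
(\partial_{x_1}^2-\lambda_0^2\Delta)u_0=\partial_{x_1}V\ \text{ in }\Omega,\qquad \nabla\varrho\cdot\nabla^\perp u_0=-\partial_\sigma\varrho\ \text{ on }\partial\Omega .\tag{1.2}
$$

### 1.1. Assumptions on $\Omega$ and $\lambda_0$

Let $\lambda\in(0,1)$ and $c=\sqrt{1-\lambda^2}/\lambda$. Following [DWZ], we call $\Omega$ *$\lambda$-simple* if each of the functions $x_1\pm cx_2$ has exactly two critical points on $\partial\Omega$, both nondegenerate. A domain with positive curvature is $\lambda$-simple for every $\lambda$.

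Exchanging the two boundary points on each level line of $x_1\pm cx_2$ defines smooth involutions $\gamma^\pm$ of $\partial\Omega$. The *chess billiard map* is $b=\gamma^+\circ\gamma^-$, and $\mathbf r(\lambda)$ denotes its rotation number. A number $\mathbf r$ is *Diophantine* if $\operatorname{dist}(n\mathbf r,\mathbb Z)\ge c'n^{-\tau'}$ for some $c',\tau'>0$ and all $n\ge1$.

Throughout we assume that
$$
\tfrac12<\lambda_0<1,\qquad \Omega\text{ is }\lambda_0\text{-simple},\qquad \mathbf r(\lambda_0)\text{ is Diophantine}.\tag{1.3}
$$
Then (1.2) has a solution $u_0\in C^\infty(\overline\Omega)$, unique up to a constant [Li, CL]. We extend it smoothly to $\mathbb R^2$.

### 1.2. Statements of results

**Theorem 1.** *Assume (1.3), and fix $V$, $\varrho$ and an integer $q\ge2$. For all small $\epsilon>0$ there is a Borel set $\Lambda_\epsilon\subset(\lambda_0-\epsilon,\lambda_0+\epsilon)$, with $|\Lambda_\epsilon|/2\epsilon\to1$ as $\epsilon\to0$, such that the following holds. For every $\lambda\in\Lambda_\epsilon$, the system (1.1) has a solution of period $2\pi/\lambda$ with $v,B\in C^q$ and*
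$$
v=-\epsilon\lambda_0\sin(\lambda t)\,\nabla^\perp u_0+O(\epsilon^{3/2}),\qquad B=x_2+\epsilon\cos(\lambda t)\,\partial_{x_1}u_0+O(\epsilon^{3/2})\quad\text{in }C^q .
$$
*Every fluid particle returns to its initial position after one period.*

No symmetry of $\Omega$, closeness to an ellipse or nondegeneracy of the forcing is assumed.

Let $\mathscr E$ be the set of all $\lambda_0$ satisfying (1.3). It has positive measure whenever it is nonempty [He1], and it is nonempty for every domain of positive curvature.

**Theorem 2.** *Fix $\Omega$, $V$, $\varrho$ and $q$. Consider the set of $\lambda\in\mathscr E$ for which (1.1) has no solution of period $2\pi/\lambda$ with $\|(v,B-x_2)\|_{C^q}\le\epsilon\log(1/\epsilon)$. Its outer measure tends to $0$ as $\epsilon\to0$.*

**Remarks.**

1. The exclusion of frequencies is to be expected, since every periodic ray is already an obstruction to solving (1.2) [Jo].
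2. The condition $\lambda_0>1/2$ makes all higher harmonics evanescent. For $\lambda_0<1/2$ the second harmonic propagates and may have an attractor of its own. We prove nothing in that range.
3. The buoyancy of each particle in our solutions is the time average of $\Phi$ along its path. Thus the rearranged density profile is linear to leading order, but we do not prescribe it exactly.
4. We make no claim about stability, or about the solution that starts from rest.

### 1.3. Related mathematical work

The relation between (1.2) and circle maps goes back to John [Jo] and Arnold [Ar]. The Diophantine case was treated by Li [Li] and, with a shorter proof, by Colin de Verdière–Li [CL]. For attractors see Colin de Verdière–Saint-Raymond [CS], Dyatlov–Wang–Zworski [DWZ] and, with viscosity, Jézéquel–Wang [JW]. These works are all linear.

On the nonlinear side, Thorpe [Th] computed formal expansions of standing internal waves in a rectangle, and Bianchini–Franzoi–Maspero [BFM] proved instability of plane waves. Small divisor methods have produced standing water waves [PT, IPT], and forced quasi-periodic Euler and $\beta$-plane flows on tori [BM, BFMT]. We know of no earlier construction of forced periodic solutions of (1.1) in a general curved container.

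The main new difficulty comes from the four points where rays are tangent to the wall. Because of them, the known estimates for the linear problem lose half of all derivatives in ordinary Sobolev spaces [CL, §3.2]. Nash–Moser theory fails in general for a loss of this size [LZ]. We measure regularity by polynomial degree instead, which makes the loss finite. This choice is suggested by the fact that the linear problem in an ellipse preserves polynomials [CL, CV].

We also use several known devices:

- mean positions as particle labels [AM];
- the good unknown [Al];
- progressing wave and boundary layer expansions [La, Se];
- approximate inverses [Ze];
- an iteration with Lipschitz dependence on a parameter [BBM].

### 1.4. Organization of the paper

**§2:** The aquarium is mapped to a disk, and the cohomological equation is solved.

**§3:** We introduce the function spaces and the tame calculus.

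**§4:** The problem is rewritten as a first order system on the disk.

**§5:** The linearized system is reduced to the boundary and solved.

**§6:** We linearize the change of coordinates and obtain an approximate inverse.

**§7:** The iteration and the measure estimates give Theorems 1 and 2.

## 2. Dynamical preliminaries

We use the theorem of Herman and Yoccoz [He2, Yo]: *an orientation preserving $C^\infty$ circle diffeomorphism with Diophantine rotation number is $C^\infty$ conjugate to a rotation.*

Let $D$ be the unit disk, with points $\eta$ and polar coordinates $(r,\theta)$. For $\sin2\alpha\ne0$, define linear functions $\ell^\pm$ and constant vector fields $Z_\pm$ by
$$
\ell^\pm=r\cos(\theta\mp\alpha),\qquad Z_\pm\ell^\pm=0,\qquad Z_\pm\ell^\mp=1 .
$$
Put $\mu_0=\lambda_0^{-2}\in(1,4)$ and $c_0=\sqrt{\mu_0-1}$.

**Lemma 2.1.** *There are $\alpha_0\in\mathbb R$, $\gamma_0>0$, $\tau_0\in\mathbb N$ and an orientation preserving diffeomorphism $Y_0:\overline D\to\overline\Omega$ such that, for $\alpha=\alpha_0$,*
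$$
Z_\pm(Y_0^1\pm c_0Y_0^2)=0,\qquad |\sin2n\alpha_0|\ge\gamma_0n^{-\tau_0}\quad(n\ge1).
$$

*Proof.* Parametrize $\partial\Omega$ positively by $\theta\in\mathbb R/2\pi\mathbb Z$ so that $b$ is a rotation. As in [CL], the identity $\gamma^\pm b\gamma^\pm=b^{-1}$ shows that $\partial_\theta\gamma^\pm$ is invariant under this rotation, hence equal to $-1$. After a shift of $\theta$ we have $\gamma^\pm(\theta)=\pm2\alpha_0-\theta$. So $b$ is the rotation by $4\alpha_0$, which gives the inequality.

On $\partial\Omega$ the function $x_1\pm c_0x_2$ is even about $\pm\alpha_0$. By Whitney's theorem on even functions it equals $A_\pm(\cos(\theta\mp\alpha_0))$ with $A_\pm\in C^\infty([-1,1])$. Simplicity of $\Omega$ gives $A_\pm'\neq0$.

The equations $Y_0^1\pm c_0Y_0^2=A_\pm(\ell^\pm)$ now define a diffeomorphism between two parallelograms. It maps $\partial D$ onto $\partial\Omega$, and hence $\overline D$ onto $\overline\Omega$. ∎

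Fix $\gamma=\gamma_0/4$ and $\tau=\tau_0+2$. Let $\mathscr D$ be the set of $\alpha$ with $|\sin2n\alpha|\ge\gamma n^{-\tau}$ for all $n\ge1$. All our small divisors come from one elementary fact. For $z\in\mathbb C$, the equation
$$
x^+e^{-i\varphi}+x^-e^{i\varphi}=z\tag{2.1}
$$
has a unique real solution when $\sin2\varphi\neq0$, and $|x^\pm|\le|z|/|\sin2\varphi|$.

**Lemma 2.2.** *Let $\alpha\in\mathscr D$ and $g\in C^\infty(\partial D;\mathbb C)$. There are unique $\kappa\in\mathbb R$ and smooth $u_\pm$, with $u_-$ of mean zero, such that*
$$
u_+-u_--2i\kappa=g,\qquad u_\pm(\pm2\alpha-\theta)=\overline{u_\pm(\theta)} .\tag{2.2}
$$
*The solution loses $\tau$ derivatives. If $g$ is real, then $u_\pm$ are real and $\kappa=0$. A real function of mean zero is also the sum of a function odd about $\alpha$ and a function odd about $-\alpha$, with the same loss.*

*Proof.* The symmetry means that $u_\pm=\sum_k u_{\pm,k}e^{ik(\theta\mp\alpha)}$ with real coefficients. Apply (2.1) for $k\ne0$. The mode $k=0$ determines $u_{+,0}$ and $\kappa$. The last two claims follow from uniqueness and complex conjugation, applied to real and to purely imaginary $g$. ∎

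## 3. Function spaces and tame operators

### 3.1. Regularity measured by degree

The map $\pi:\mathbb S^3\subset\mathbb C^2\to\overline D$, $\pi(z_1,z_2)=z_1$, carries the round measure to a multiple of Lebesgue measure. Define
$$
\mathcal H^s=\{u: u\circ\pi\in H^s(\mathbb S^3)\}.
$$
Let $\mathcal P_n$ be the polynomials of degree at most $n$ on $D$. The spherical harmonics of degree at most $n$ that are invariant under rotations of $z_2$ span $\pi^*\mathcal P_n$. Therefore
$$
\|u\|_s^2\simeq\sum_n(1+n)^{2s}\|u_n\|_{L^2(D)}^2,
$$
where $u_n$ is the component of $u$ in $\mathcal P_n\ominus\mathcal P_{n-1}$.

On $\partial D$, $\|\cdot\|_s$ denotes the usual Sobolev norm. Functions may take values in a Hilbert space.

**Lemma 3.1.** *Let $s\ge1$ be an integer.*

*(a) If $T\mathcal P_n\subset\mathcal P_{n+c}$ and $\|Tu\|_{L^2}\lesssim(1+n)^d\|u\|_{L^2}$ on $\mathcal P_n$, then $T:\mathcal H^{s+d}\to\mathcal H^s$ is bounded.*

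*(b) Differentiation maps $\mathcal H^{s+2}$ to $\mathcal H^s$. So does division by $1-r^2$, on functions vanishing on $\partial D$. The trace maps $\mathcal H^{s+1}$ to $H^s(\partial D)$. Also $H^s(D)\subset\mathcal H^s$ and $\mathcal H^{2s+2}\subset C^s(\overline D)$.*

*(c) $Z_\pm$ has a right inverse $I_\pm$ that is bounded on $\mathcal H^s$.*

*(d) Let $\Delta_a^{-1}$ be the Dirichlet inverse of $a\partial_{x_1}^2+\partial_{x_2}^2$ on $\Omega$, transported to $D$ by $Y_0$. For $|\beta|\le2$, the operator $\partial^\beta\Delta_a^{-1}$ is bounded on $\mathcal H^s$, uniformly for $a$ in compact subsets of $(0,\infty)$.*

*Proof.* (a) Split $u$ into pieces $u^{(j)}$ of degree about $2^j$. The $k$-th piece of $Tu$ has norm at most $C\sum_{j\ge k-C}2^{jd}\|u^{(j)}\|_{L^2}$. Since $s>0$, Young's inequality applies.

(b) For derivatives use (a) and Markov's inequality $\|\nabla u\|_{L^2}\lesssim n^2\|u\|_{L^2}$ on $\mathcal P_n$. For division apply (a) to $u\mapsto(u-u_h)/(1-r^2)$, where $u_h$ is the harmonic extension of the trace; the required bound follows from the inequalities of Hardy and Markov. The other claims follow from the trace theorem, the chain rule and Sobolev embedding on $\mathbb S^3$.

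(c) Integrate along $Z_\pm$, starting from the perpendicular diameter, and use (a).

(d) A diffeomorphism $\phi$ of $\overline D$ lifts to the diffeomorphism
$$
(z_1,z_2)\mapsto\Big(\phi(z_1),\ z_2\sqrt{(1-|\phi(z_1)|^2)/(1-|z_1|^2)}\Big)
$$
of $\mathbb S^3$, so it preserves $\mathcal H^s$. A linear map and the Riemann map therefore reduce (d) to the Laplacian of $D$. Its Dirichlet inverse maps $\mathcal P_n$ to $\mathcal P_{n+2}$ and $L^2$ to $H^2$, so (a) applies. A Neumann series extends the bound to nearby $a$, which gives uniformity. ∎

By (b), Taylor's formula at $\partial D$ holds in this scale, to any fixed order, with a finite loss of derivatives.

### 3.2. Tame families

Our objects depend on a *state* $\mathbf w=(\alpha,\epsilon,w)$, where $w$ is the smooth unknown introduced in §4.3. The *base state* is $\mathbf w_0=(\alpha_0,0,0)$. Put
$$
|\mathbf w-\mathbf w'|_s=|\alpha-\alpha'|+|\epsilon-\epsilon'|+\|w-w'\|_s,\qquad |\mathbf w|_s=|\mathbf w-\mathbf w_0|_s .
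$$

A family of linear operators $A(\mathbf w)$, defined on some set of states, is *tame of order $d$* if there is $p$ with the following property. For all large $s_0$, all $S\ge s\ge s_0$, and all states that are small enough in $|\cdot|_{s_0+p}$ (depending on $S$),
$$
\begin{aligned}
\|A(\mathbf w)g\|_s&\lesssim\|g\|_{s+d}+\mathfrak m\|g\|_{s_0+d},\\
\|(A(\mathbf w)-A(\mathbf w'))g\|_s&\lesssim|\mathbf w-\mathbf w'|_{s_0+p}\big(\|g\|_{s+d}+\mathfrak m\|g\|_{s_0+d}\big)+|\mathbf w-\mathbf w'|_{s+p}\|g\|_{s_0+d}.
\end{aligned}
$$
Here $\mathfrak m=|\mathbf w|_{s+p}+|\mathbf w'|_{s+p}$. A family of functions is *tame* if it obeys the same bounds with every norm of $g$ replaced by $1$. Operator valued functions are measured in $C^s(\mathbb S^3)$ or $C^s(\partial D)$; by Sobolev embedding this affects only $p$.

We use four rules.

**(T1)** Smooth functions of the state and of finitely many of its derivatives are tame. So are smooth functions, derivatives and traces of tame functions. Multiplication by a tame function is tame of order $0$. These are the standard Moser estimates on $\mathbb S^3$ (see [Ha, Part II]), combined with Lemma 3.1(b).

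**(T2)** Orders add under composition, and a tame operator maps tame functions to tame functions. Rotation by $\alpha$ and the operators $I_\pm$ are tame of order $1$. On $\alpha\in\mathscr D$, the solution operator of Lemma 2.2 is tame of finite order, because $1/x-1/x'=(x'-x)/xx'$.

**(T3)** Suppose that $A$ is tame of order $d\ge0$ and
$$
\|Ag\|_s\lesssim|\mathbf w|_{s_0+p}\|g\|_s+|\mathbf w|_{s+p}\|g\|_{s_0}.\tag{3.1}
$$
Then $(I+A)^{-1}$ exists and is tame of order $d$. Indeed, for a small $\delta>0$,
$$
\|A^kg\|_s\le\delta^k\|g\|_s+Ck\delta^{k-1}|\mathbf w|_{s+p}\|g\|_{s_0},
$$
and the resolvent identity controls differences. Note that (3.1) holds if $A$ is tame of order $0$ and $A(\mathbf w_0)=0$.

**(T4)** Fix $m\in\mathbb N$. Let $\Pi^+$ project onto positive frequencies on $\partial D$, and let $D_\theta=-i\partial_\theta$. A *symbol* is an expression $\mathsf a=\sum_{j=0}^m\mathsf a_j(\theta)n^{-j}$ with tame, possibly operator valued, coefficients. Put
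$$
\operatorname{Op}(\mathsf a)=\sum_j\mathsf a_jD_\theta^{-j}\Pi^+ .
$$
Up to tame operators of order $-m-1$ we have
$$
\operatorname{Op}(\mathsf a)\operatorname{Op}(\mathsf a')=\operatorname{Op}(\mathsf a\#\mathsf a'),\qquad \mathsf a\#\mathsf a'=\sum_k\frac1{k!}\,\partial_n^k\mathsf a\;D_\theta^k\mathsf a'\mod n^{-m-1}.
$$
To see this, expand $k^{-j}1_{k>0}$ about $k=n$ in the Fourier matrix. The remainder is $O(\langle k-n\rangle^{2m+2}n^{-m-1})$.

The same argument shows that any product of multiplications and of copies of $\partial_\theta^{-1}$, followed on the right by $\Pi^+$, is some $\operatorname{Op}(\mathsf a)$ up to such a remainder. A symbol with invertible leading coefficient has a $\#$-inverse.

## 4. The equations in characteristic coordinates

### 4.1. Mean positions

Rescale time so that the period is $2\pi$, and put $\mu=\lambda^{-2}$. Write $\langle f\rangle$ for the time average and $[f]=f-\langle f\rangle$. Let $\partial_t^{-1}$ be the primitive of mean zero.

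Let $\mathfrak h$ be the space of even functions of mean zero in $H^{q+3}(\mathbb R/2\pi\mathbb Z)$. We split it as $\mathfrak h=\mathbb R\cos t\oplus\mathfrak h'$, where $\mathfrak h'$ contains the harmonics $n\ge2$.

Label each particle by its mean position $Y$, so that its path is $X=Y+\xi(t,Y)$ with $\xi\in\mathfrak h^2$. Write
$$
\partial_j=\partial/\partial Y^j,\qquad \{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g,\qquad a\wedge a'=a^1a'^2-a^2a'^1 .
$$
Give the particle the buoyancy $B=\langle\Phi(X)\rangle$, where $\Phi(X)=X^2+\epsilon V(X)\cos t$. With this choice $\{\Phi(X),B\}$ has mean zero, so we can define
$$
E^1=-\partial_t^{-1}\sum_{i=1}^2\{\partial_tX^i,X^i\}-\mu\,\partial_t^{-2}\{\Phi(X),B\},\qquad E^2=\big[\{X^1,X^2\}\big].\tag{4.1}
$$
The equation $E^2=0$ says that the motion is incompressible. The equation $E^1=0$ says that the form $\lambda^2\partial_t^2X\cdot dX-B\,d\Phi(X)$ is closed. On a simply connected domain this is the momentum equation in (1.1).

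The bilinear map $(f,g)\mapsto\partial_t^{-1}(g\,\partial_tf)$ is bounded on even functions in $H^{q+3}$. Hence $E=(E^1,E^2)$ is a smooth $\mathfrak h^2$-valued function of $(\partial_1\xi,\partial_2\xi,\xi,Y,\mu,\epsilon)$.

It is affine in $\partial_2\xi$, with a coefficient close to the identity when $\partial_1\xi$ and $\epsilon$ are small. So $E$ is an invertible multiple of
$$
F_1=\partial_2\xi-G(\partial_1\xi,\xi,Y,\mu,\epsilon),
$$
with $G$ smooth. For $\epsilon=0$, the function $G$ depends only on $(\partial_1\xi,\mu)$ and vanishes when $\partial_1\xi=0$.

### 4.2. Characteristic speeds

Let $M$ be the derivative of $G$ in its first argument. When $\partial_1\xi=0$ and $\epsilon=0$, it acts on the $n$-th harmonic by
$$
\begin{pmatrix}0&a_n\\-1&0\end{pmatrix},\qquad a_n=1-\mu/n^2 .
$$
For $\mu=\mu_0$ and $n=1$ the eigenvalues are $\pm c_0$. For $n\ge2$ they are $\pm i\sqrt{a_n}$, with $1-\mu_0/4\le a_n\le1$.

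So near this point $M$ has two simple real eigenvalues $c_\pm$, with eigenvectors $r_\pm$, and the rest of its spectrum stays away from the real axis. The corresponding spectral projections $P_+,P_-,P_e$ are smooth functions of the arguments of $G$.

Define
$$
e_\pm=(-c_\pm,1)+G-c_\pm\partial_1\xi .
$$
On solutions, $e_\pm=(\partial_2-c_\pm\partial_1)X$. The following identity is what allows us to treat tangent rays.

**Lemma 4.1.** $[r_\pm\wedge e_\pm]=0$.

*Proof.* Let $k$ denote the first argument of $G$. The equation $E^2=0$ gives the identity $G^2+k^1+[k\wedge G]=0$. Differentiate it in $k$ in the direction $r_\pm$:
$$
c_\pm r_\pm^2+r_\pm^1+[r_\pm\wedge(G-c_\pm k)]=0 .
$$
This is the claim. ∎

### 4.3. The system on the disk

The region filled by the mean positions is unknown, and so are the rays. We parametrize the region by an unknown embedding $Y:\overline D\to\mathbb R^2$, and require the rays to be the integral curves of $Z_\pm$.

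From now on $\xi$ is a function on $\overline D$, and $\partial_j$ are the vector fields on $\overline D$ dual to $dY^j$. We add a counterterm $\vartheta\in\mathfrak h$. The unknown is
$$
w=(Y-Y_0,\ \xi,\ \mu-\mu_0,\ \vartheta),
$$
and we solve $F(\mathbf w)=(F_1,F_2^+,F_2^-,F_3)=0$, where
$$
F_2^\pm=Z_\pm Y^1+c_\pm Z_\pm Y^2,\qquad F_3=\varrho(X,\epsilon\cos t)\big|_{\partial D}-\vartheta(t).\tag{4.2}
$$
The map $F$ is tame, and $F(\mathbf w_0)=0$ by Lemma 2.1.

**Lemma 4.2.** *A zero of $F$ sufficiently close to $\mathbf w_0$ has $\vartheta=0$ and gives a periodic solution of (1.1).*

*Proof.* The map $X(t,\cdot)$ is close to $Y_0$, so it embeds $\overline D$ onto $\{\varrho(\cdot,\epsilon\cos t)\le\vartheta(t)\}$. By $E^2=0$, the area of this set does not depend on $t$.

That area is greater than, equal to or less than $|\Omega|$ according to the sign of $\vartheta(t)$. So this sign is constant. Since $\langle\vartheta\rangle=0$, we get $\vartheta=0$. Thus boundary particles stay on the wall, and (4.1) gives the interior equations. ∎

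## 5. Reduction to boundary

Put $\rho_\pm=Z_\pm Y^2$, which does not vanish near $\mathbf w_0$. The linearization of $F_1$ in $\xi$ is
$$
L=\partial_2-M\partial_1-\partial_\xi G .
$$
We replace $L$, and the tangent vector $\partial_\theta X$, by expressions that agree with them on solutions:
$$
\mathcal L=\mathcal A_+Z_++\mathcal A_-Z_--\partial_\xi G,\qquad \mathcal A_\pm=\pm\frac{M-c_\mp}{\rho_\pm(c_+-c_-)},
$$
$$
\mathbf t=-\sin(\theta-\alpha)\rho_-e_--\sin(\theta+\alpha)\rho_+e_+ .
$$
Indeed, $Z_\pm=\rho_\pm(\partial_2-c_\pm\partial_1)+F_2^\pm\partial_1$. Therefore
$$
\mathcal L=L+(\mathcal A_+F_2^++\mathcal A_-F_2^-)\partial_1,\qquad Z_\pm X=\rho_\pm(e_\pm+F_1)+F_2^\pm\partial_1X ,\tag{5.1}
$$
while $\partial_\theta=-\sin(\theta-\alpha)Z_--\sin(\theta+\alpha)Z_+$ on $\partial D$.

On $\partial D$ define
$$
\mathcal Bu=[u\wedge\mathbf t],\qquad J=\partial_rX\wedge\partial_\theta X,\qquad \mathbf j=\frac{J}{\nabla\varrho(X,\epsilon\cos t)\cdot\partial_rX}.
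$$
At the base state $\mathbf j=|\partial_\theta Y_0|/|\nabla\varrho|$, which is positive and independent of $t$.

**Proposition 5.1.** *There are $m\in\mathbb N$ and real tame functions $\kappa_0,\dots,\kappa_m$ of the state, defined for $\alpha\in\mathscr D$ and vanishing at $\mathbf w_0$, with the following property. Put $\kappa(n)=\sum_j\kappa_jn^{-j}$, and call a state* admissible *if $\alpha\in\mathscr D$ and*
$$
|\sin2(n\alpha-\kappa(n))|\ge\gamma n^{-\tau}\qquad\text{for all }n\ge1 .\tag{5.2}
$$
*On admissible states, the problem*
$$
\mathcal Lu=f\ \text{ in }D,\qquad \mathcal Bu-[\mathbf j\dot\vartheta]=g\ \text{ on }\partial D\tag{5.3}
$$
*has a tame solution operator $(f,g)\mapsto(u,\dot\vartheta)$ of finite order. Here $f$ is $\mathfrak h^2$-valued, $g$ is $\mathfrak h$-valued and $\dot\vartheta\in\mathfrak h$.*

The number $\kappa(n)$ is a phase shift that rays acquire at the wall. The proof occupies the rest of this section. The integer $m$ is chosen at the end, and $O(1)$ in an order denotes a number independent of $m$. The loss $p$ on the state may depend on $m$.

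### 5.1. The interior equation

**Lemma 5.2.** *$\mathcal L$ has a right inverse $R$ that is tame of order $1$.*

*Proof.* Let $P_i^0$ be the spectral projections at $\mathbf w_0$, and put $T=\sum_iP_iP_i^0$. Then
$$
T^{-1}\mathcal LT=\operatorname{diag}(\rho_+^{-1}Z_+,\ \rho_-^{-1}Z_-,\ \mathcal E)+C .
$$
Here $C$ is a tame function vanishing at $\mathbf w_0$, and $\mathcal E$ is a first order operator with tame coefficients.

At $\mathbf w_0$, the operator $\mathcal E$ acts on the harmonic $n\ge2$ by
$$
\mathcal E_0u=(\partial_2u^1-a_n\partial_1u^2,\ \partial_2u^2+\partial_1u^1).
$$
A right inverse is
$$
\mathcal E_0^{-1}f=(a_n\partial_1\chi+\partial_2\psi,\ \partial_2\chi-\partial_1\psi),\qquad \psi=\Delta_{a_n}^{-1}f^1,\quad\chi=\Delta_{a_n}^{-1}f^2 .
$$
By Lemma 3.1(d), both $\mathcal E_0^{-1}$ and $\nabla\mathcal E_0^{-1}$ are bounded on $\mathcal H^s$.

Put $R_0=\operatorname{diag}(I_+\rho_+,I_-\rho_-,\mathcal E_0^{-1})$. Then $T^{-1}\mathcal LTR_0=I+A$, with $A=CR_0+(\mathcal E-\mathcal E_0)\mathcal E_0^{-1}$. This operator is tame of order $1$, and it satisfies (3.1) by Lemma 3.1(c),(d). Take $R=TR_0(I+A)^{-1}T^{-1}$. ∎

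### 5.2. Progressing waves

We describe the waves with phase $\ell^+$. The construction for $\ell^-$ is the same with the signs exchanged.

Let $a=\sum_{n\ge1}x_n\sin n(\theta-\alpha)$, and let $U_n$ be the Chebyshev polynomials of the second kind, with $U_{-1}=0$. Put $H_0=\sum_nx_nU_{n-1}$. Obtain $H_{j+1}$ from $H_j$ by the linear substitution
$$
U_{n-1}\mapsto\frac{U_n-U_{n-2}}{2n}.
$$
Then $H_{j+1}'=H_j$.

The functions $U_{n}(\ell^+)$ lie in $\mathcal P_n\ominus\mathcal P_{n-1}$ and have $L^2(D)$ norm $\sqrt\pi$. Hence $\|H_j(\ell^+)\|_s\lesssim\|a\|_{s-j}$. On $\partial D$,
$$
\sin(\theta-\alpha)H_0=a,\qquad H_{j+1}=-\partial_\theta^{-1}\big(\sin(\theta-\alpha)H_j\big),\tag{5.4}
$$
where $\partial_\theta^{-1}$ is the primitive of mean zero.

We look for an approximate solution $W_+a=\sum_{j=0}^mA_jH_j(\ell^+)$. For an $\mathfrak h^2$-valued function $A$,
$$
\mathcal L\big(AH_j(\ell^+)\big)=(\mathcal A_-A)\,H_j'(\ell^+)+(\mathcal LA)\,H_j(\ell^+).
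$$
So we need $\mathcal A_-A_0=0$ and $\mathcal A_-A_{j+1}=-\mathcal LA_j$.

The operator $\mathcal A_-$ annihilates $r_+$ and is invertible on $\ker P_+$. Moreover, for a scalar function $f$,
$$
P_+\mathcal L(fr_+)=(\rho_+^{-1}Z_+f+C_+f)\,r_+,
$$
where $C_+$ is defined by $P_+\mathcal Lr_+=C_+r_+$.

Take $A_0=f_0r_+$ with $f_0=\exp(-I_+(\rho_+C_+))$, so that $P_+\mathcal LA_0=0$. Suppose that $P_+\mathcal LA_j=0$. Solve $\mathcal A_-A_{j+1}=-\mathcal LA_j$ in $\ker P_+$. Then add a multiple of $r_+$ to arrange $P_+\mathcal LA_{j+1}=0$; this is a scalar transport equation, which we solve using $f_0$ and $I_+$.

All $A_j$ are tame, and
$$
\mathcal LW_+a=(\mathcal LA_m)H_m(\ell^+)
$$
is tame of order $-m+O(1)$.

By Lemma 4.1,
$$
\mathcal BA_0=\sin(\theta-\alpha)\,\beta_+,\qquad \beta_+=-f_0\rho_-[r_+\wedge e_-].
$$
Together with (5.4), this gives
$$
\mathcal BW_+a=\beta_+a+\sum_{j\ge1}(\mathcal BA_j)H_j .
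$$
The right side is a real operator built from multiplications and $\partial_\theta^{-1}$, and there is no singularity at the points of tangency. By (T4) it has an $\mathfrak h_{\mathbb C}$-valued symbol $\mathsf S_+$ with leading term $\beta_+$. We define $W_-$, $\beta_-$ and $\mathsf S_-$ in the same way.

At $\mathbf w_0$ the vectors $r_\pm$ are constant multiples of $(\mp c_0,1)\cos t$, and $A_j=0$ for $j\ge1$. So there $\mathsf S_\pm=\beta_\pm$ is a nowhere vanishing real function of $\theta$ times $\cos t$. We choose the signs of $r_\pm$ so that these functions are positive.

### 5.3. Boundary layers

Put $\nu=1-r$. Near $\partial D$ write $\mathcal L=\mathcal A^\nu\partial_\nu+\mathcal A^\theta\partial_\theta-\partial_\xi G$, and set
$$
\sigma(\theta,z)=(z\mathcal A^\nu+i\mathcal A^\theta)\big|_{\nu=0}.
$$

Consider the base state. On the first harmonic, $\sigma$ is invertible for $z\notin i\mathbb R$. On each harmonic $n\ge2$ it is singular at exactly one point of $\{\operatorname{Re}z<0\}$, and these points lie in a compact subset of that half plane, independent of $n$ and $\theta$.

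Fix a contour $\Gamma\subset\{\operatorname{Re}z<0\}$ around this compact set. Then $\sigma$ is boundedly invertible near $\Gamma$ for all states near $\mathbf w_0$.

Let $\chi(\nu)$ be a cutoff equal to $1$ near $\nu=0$. For $\varphi=\sum_n\varphi_ne^{in\theta}$ with values in $\mathfrak h'_{\mathbb C}$, define
$$
W_e\varphi=\chi(\nu)\sum_{n\ge1}\sum_{j=0}^mn^{-j}e^{in\theta}\,\frac1{2\pi i}\oint_\Gamma e^{n\nu z}\,w_j(\theta,z)\,dz\ (\varphi_n,0),\qquad w_0=\sigma^{-1}\mathcal A^\nu|_{\nu=0}.
$$

To determine the $w_j$, expand the coefficients of $\mathcal L$ to order $m$ in $\nu$. Under the contour integral, multiplication by $n\nu$ acts as $-\partial_z$.

The term of order $n$ vanishes, because $\sigma w_0$ does not depend on $z$. The term of order $n^{1-j}$ is $\sigma w_j$ plus a differential expression in $w_0,\dots,w_{j-1}$. Setting it equal to zero defines $w_j$, which is tame and holomorphic near $\Gamma$.

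The map
$$
\varphi\mapsto\chi\,\nu^k\sum_{n\ge1}n^{-j}e^{in\theta+n\nu z}\varphi_n
$$
is bounded from $H^{s-j-k}(\partial D)$ to $H^s(D)\subset\mathcal H^s$, uniformly for $z\in\Gamma$. It follows that $\mathcal LW_e$ is tame of order $-m+O(1)$. Also $\mathcal BW_e=\operatorname{Op}(\mathsf S_e)$ for a symbol $\mathsf S_e$ with values in the operators from $\mathfrak h'_{\mathbb C}$ to $\mathfrak h_{\mathbb C}$.

At $\mathbf w_0$, the operator $\frac1{2\pi i}\oint w_0\,dz$ acts on the harmonic $n\ge2$ as the projection onto one of the two eigenlines of $M$, along the other. Neither line contains a nonzero real vector. So the image of $(1,0)$ is nonzero, and so is its wedge product with the real vector $\mathbf t$. These bounds are uniform in $n$ and $\theta$.

Write each symbol as $\mathsf S=(\mathsf S^1,\mathsf S')$ according to $\mathfrak h=\mathbb R\cos t\oplus\mathfrak h'$. We have shown that $\mathsf S_e'$ has an invertible leading coefficient near $\mathbf w_0$. Let $\mathsf R$ be its $\#$-inverse, and define the scalar symbols
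$$
\mathsf s_\pm=\mathsf S^1_\pm-\mathsf S_e^1\#\mathsf R\#\mathsf S'_\pm .
$$
At $\mathbf w_0$ they are positive functions of $\theta$, independent of $n$.

### 5.4. A normal form

**Lemma 5.3.** *For $\alpha\in\mathscr D$ there are scalar symbols $\mathsf a_\pm$ and $\mathsf a$ with nonvanishing leading coefficients, and real tame $\kappa_0,\dots,\kappa_m$, such that*
$$
\mathsf a_\pm(\pm2\alpha-\theta,n)=\overline{\mathsf a_\pm(\theta,n)},\qquad \mathsf s_\pm\#\mathsf a_\pm=\mathsf a\,e^{\pm i\kappa(n)}\mod n^{-m-1}.
$$
*At $\mathbf w_0$, all $\kappa_j$ vanish.*

*Proof.* At leading order put $\mathsf a_{\pm,0}=e^{u_\pm}$. The two equations have a common solution $\mathsf a_0$ exactly when
$$
u_+-u_--2i\kappa_0=\log\mathsf s_{-,0}-\log\mathsf s_{+,0}.
$$
The logarithms are defined because $\mathsf s_{\pm,0}$ are close to positive functions. This is equation (2.2).

At order $n^{-j}$ put $\mathsf a_{\pm,j}=\mathsf a_{\pm,0}u_\pm$, with new unknowns $u_\pm$, and divide by $\mathsf a_0e^{\pm i\kappa_0}$. The equations become
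$$
u_\pm=\mathsf a_j/\mathsf a_0\pm i\kappa_j+g_\pm,
$$
where $g_\pm$ are determined by the earlier steps. Their difference is again (2.2). Once it is solved, either equation defines $\mathsf a_j$.

At $\mathbf w_0$ the first right side is real, and all the later ones vanish. ∎

This defines the functions $\kappa_j$ of Proposition 5.1. The base state is admissible by Lemma 2.1.

### 5.5. Proof of Proposition 5.1

1\. We first build a parametrix. Let $x_n^\pm$ be real sequences, and put $f_\pm=\sum_{n\ge1}x_n^\pm e^{in(\theta\mp\alpha)}$. By the symmetry in Lemma 5.3, the function $\operatorname{Im}\operatorname{Op}(\mathsf a_\pm)f_\pm$ is odd about $\pm\alpha$. So for $\varphi$ with positive frequencies we can define
$$
U=\sum_\pm W_\pm\operatorname{Im}\operatorname{Op}(\mathsf a_\pm)f_\pm+\operatorname{Im}W_e\operatorname{Op}(\mathsf R)\Big(\varphi-\sum_\pm\operatorname{Op}(\mathsf S'_\pm\#\mathsf a_\pm)f_\pm\Big).
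$$
By (T4) and Lemma 5.3, up to operators of order $-m+O(1)$ applied to $(f_\pm,\varphi)$,
$$
(\mathcal BU)'=\operatorname{Im}\varphi,\qquad (\mathcal BU)^1=\operatorname{Im}\big(\operatorname{Op}(\mathsf S_e^1\#\mathsf R)\varphi+\operatorname{Op}(\mathsf a)z\big).
$$
Here $z=\sum_{n\ge1}z_ne^{in\theta}$, with
$$
z_n=x_n^+e^{-i(n\alpha-\kappa(n))}+x_n^-e^{i(n\alpha-\kappa(n))}.\tag{5.5}
$$

A real function $g$ equals $\operatorname{Im}(2i\Pi^+g)$ plus its mean over $\theta$. Given $g=(g^1,g')$, choose
$$
\varphi=2i\Pi^+g',\qquad z=\Pi^+\operatorname{Op}(\mathsf a^{-1})\big(2i\Pi^+g^1-\operatorname{Op}(\mathsf S_e^1\#\mathsf R)\varphi\big),
$$
where $\mathsf a^{-1}$ is the $\#$-inverse. Then solve (5.5) for $x_n^\pm$ by (2.1). By (5.2), this last step is tame of order $O(1)$.

Write $U=Wg$. The operator $W$ is tame of order $O(1)$, and $\mathcal LW$ and $\mathcal BW-I$ are tame of order $-m+O(1)$. Put $W'=(I-R\mathcal L)W$. Then
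$$
\mathcal LW'=0,\qquad \mathcal BW'=I+K,\qquad K\text{ tame of order }-m+O(1).
$$

2\. At the base state we can solve (5.3) with $f=0$ directly. Choose $\dot\vartheta$ so that $g+\mathbf j\dot\vartheta$ has mean zero over $\theta$. On the $n$-th harmonic look for $u=\nabla^\perp\psi$. Then $\mathcal Bu=\partial_\theta\psi$, and we need
$$
(a_n\partial_1^2+\partial_2^2)\psi=0,\qquad \psi|_{\partial D}=\partial_\theta^{-1}(g+\mathbf j\dot\vartheta).
$$
For $n\ge2$ this is an elliptic Dirichlet problem, uniformly in $n$.

For $n=1$, Lemma 2.2 writes the boundary value as $\sum_\pm\sum_ky_k^\pm\cos k(\theta\mp\alpha_0)$. We take $\psi=\sum_\pm\sum_ky_k^\pm T_k(\ell^\pm)$, with the Chebyshev polynomials $T_k$.

This defines a fixed operator $g\mapsto(W_0g,\Theta_0g)=(u,\dot\vartheta)$ of order $O(1)$.

3\. Let $K_0=K(\mathbf w_0)$. For $g_1$ on $\partial D$ put
$$
u=W'g_1-(I-R\mathcal L)W_0K_0g_1,\qquad\dot\vartheta=-\Theta_0K_0g_1 .
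$$
Then $\mathcal Lu=0$ and $\mathcal Bu-[\mathbf j\dot\vartheta]=(I+A)g_1$, where $A$ is tame of order $-m+O(1)$. By Step 2, $A(\mathbf w_0)=0$.

Now fix $m$ so large that $A$ has order at most $0$. By (T3), $I+A$ has a tame inverse. This solves (5.3) for $f=0$. For general $f$, add $Rf$ and replace $g$ by $g-\mathcal BRf$. ∎

## 6. The approximate inverse

It remains to linearize the equations that keep the rays straight. For a vector field $\zeta$ on $\overline D$, write $\zeta^\pm=\zeta\ell^\pm$.

**Lemma 6.1.** *For $\alpha\in\mathscr D$ there are a linear functional $\Lambda(y_+,y_-,h)$ and a linear map $(y_+,y_-,h)\mapsto\zeta$, both tame of finite order, such that*
$$
Z_\pm\zeta^\pm=y_\pm\ \text{ in }D,\qquad\zeta r=h\ \text{ on }\partial D\tag{6.1}
$$
*whenever $\Lambda=0$. If (6.1) has a smooth solution with $h=0$, then*
$$
\sum_\pm\int_D\frac{y_\pm}{1-(\ell^\pm)^2}\,d\eta=0 .\tag{6.2}
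$$

*Proof.* On $\partial D$ write $\zeta=h\partial_r+\zeta^\theta\partial_\theta$. Then $\zeta^\pm=h\cos(\theta\mp\alpha)-\zeta^\theta\sin(\theta\mp\alpha)$, so the boundary condition reads
$$
\sin(\theta+\alpha)\zeta^+-\sin(\theta-\alpha)\zeta^-=h\sin2\alpha .
$$
Look for
$$
\zeta^\pm=I_\pm y_\pm+k_\pm(\ell^\pm)+\big(1-(\ell^\pm)^2\big)H_\pm(\ell^\pm),
$$
with $k_\pm$ affine. There is a unique choice of $k_\pm$ for which the boundary condition holds at the four zeros of $\sin(\theta-\alpha)\sin(\theta+\alpha)$. These zeros are simple, so we can divide by this product. We obtain
$$
\sin(\theta-\alpha)H_+-\sin(\theta+\alpha)H_-=g_1,
$$
where $g_1$ depends linearly and tamely on the data. Let $\Lambda$ be the mean of $g_1$. Lemma 2.2 splits $g_1-\Lambda$ into two odd functions, and these determine $H_\pm$ as in §5.2.

For (6.2), note that when $h=0$ the form $\zeta^\pm d\ell^\pm/(1-(\ell^\pm)^2)$ restricts to $\zeta^\theta d\theta$ on $\partial D$. Its differential is
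$$
\mp\frac{y_\pm}{1-(\ell^\pm)^2}\,d\ell^+\wedge d\ell^- ,
$$
which is integrable on $D$. Integrate along chords, and subtract the two resulting identities. ∎

**Proposition 6.2.** *On admissible states there is a tame operator $\Psi$ of finite order such that*
$$
D_wF\,\Psi f=f+Q(F,\Psi f),\tag{6.3}
$$
*where $Q$ is a bilinear differential expression with tame coefficients.*

*Proof.* 1. Write a variation of $w$ in the form
$$
\dot Y=\zeta Y,\qquad \dot\xi=u+\zeta\xi,\qquad\dot\mu,\qquad\dot\vartheta ,
$$
with a vector field $\zeta$ on $\overline D$, and put $h=\zeta r|_{\partial D}$. We write $\equiv$ for equality up to terms that are bilinear in $F$, the variation, and their derivatives.

The function $F_1$ is invariant under reparametrization of the disk. So its variation is $Lu-\dot\mu\,\partial_\mu G+\zeta F_1$. By (5.1),
$$
\dot F_1\equiv\mathcal Lu-\dot\mu\,\partial_\mu G .
$$

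The form $dY^1+c_\pm dY^2$ is also invariant. It equals $\omega_\pm d\ell^\pm+F_2^\pm d\ell^\mp$, where $\omega_\pm=Z_\mp Y^1+c_\pm Z_\mp Y^2\ne0$. Take its Lie derivative along $\zeta$ and evaluate on $Z_\pm$. This gives
$$
\dot F_2^\pm\equiv\omega_\pm Z_\pm\zeta^\pm+\rho_\pm\dot c_\pm ,
$$
where $\dot c_\pm$ is the variation of $c_\pm$ caused by $(u,\dot\mu)$ at fixed $Y$.

Finally, $\dot F_3=\nabla\varrho\cdot(u+\zeta X)-\dot\vartheta$. Expand $u+\zeta X$ in the basis $\partial_rX,\partial_\theta X$, and use $\nabla\varrho\cdot\partial_\theta X=\partial_\theta F_3$. We find
$$
\mathbf j\,(\dot F_3+\dot\vartheta)\equiv u\wedge\partial_\theta X+hJ\equiv u\wedge\mathbf t+h\langle J\rangle .
$$
The last step uses (5.1) and the fact that $[J]$ is a multiple of $E^2$.

2\. Let $f=(f_1,f_2^\pm,f_3)$ be given, and let $\dot\mu$ be arbitrary for the moment. Proposition 5.1 gives $(u,\dot\vartheta)$ with
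$$
\mathcal Lu=f_1+\dot\mu\,\partial_\mu G,\qquad\mathcal Bu-[\mathbf j\dot\vartheta]=[\mathbf jf_3].
$$
Put
$$
h=\frac{\langle\mathbf j(f_3+\dot\vartheta)-u\wedge\mathbf t\rangle}{\langle J\rangle},\qquad y_\pm=\frac{f_2^\pm-\rho_\pm\dot c_\pm}{\omega_\pm}.
$$
If $\Lambda(y_+,y_-,h)=0$, then Lemma 6.1 provides $\zeta$, and Step 1 gives (6.3).

3\. The condition $\Lambda=0$ is an affine equation for $\dot\mu$, with a tame coefficient. It suffices to show that this coefficient is nonzero at $\mathbf w_0$.

Take $f=0$ and $\dot\mu=1$ there. Since $\partial_\mu G=0$, we get $u=0$, $\dot\vartheta=0$ and $h=0$. Also $\omega_\pm=\pm2c_0\rho_\mp$ and $\dot c_\pm=\pm1/2c_0$. Hence
$$
y_\pm=-\frac{\rho_\pm}{4c_0^2\rho_\mp}.
$$
These two functions have the same constant sign, so (6.2) fails. Therefore $\Lambda\ne0$. ∎

At the base state $\Psi$ is an exact right inverse, and it preserves smoothness because both Neumann series reduce to the identity. Define
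$$
w_\alpha=-\Psi\partial_\alpha F,\qquad w_\epsilon=-\Psi\partial_\epsilon F\qquad\text{at }\mathbf w_0 .
$$

**Lemma 6.3.** *The $\xi$-component of $w_\alpha$ vanishes, and its $\mu$-component is nonzero. The $\xi$-component of $w_\epsilon$ is $(\nabla^\perp u_0\circ Y_0)\cos t$.*

*Proof.* Only $F_2^\pm$ depend on $\alpha$. So for $w_\alpha$ we have $u=0$ and $h=0$.

From $\partial_\alpha\ell^\pm=(\ell^\pm\cos2\alpha-\ell^\mp)/\sin2\alpha$ we obtain $\partial_\alpha F_2^\pm=\omega_\pm/\sin2\alpha_0$. If the $\mu$-component vanished, we would have $y_+=y_-=-1/\sin2\alpha_0$. This contradicts (6.2).

For $w_\epsilon$, the field $u$ is divergence free and solves the linearization of (1.1). Its flux through $\partial\Omega$ vanishes, and the area of $\Omega_\sigma$ is constant, so $\dot\vartheta=0$. The stream function of its first harmonic therefore solves (1.2). The other harmonics solve homogeneous elliptic problems and vanish. ∎

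## 7. The nonlinear problem

### 7.1. The iteration

Fix a large constant $C_1$. For small $\epsilon>0$ let $I=[\alpha_0-C_1\epsilon,\ \alpha_0+C_1\epsilon]$. For a function of $\alpha$ defined on a subset of $I$, put
$$
\|w\|_s^*=\sup_\alpha\|w(\alpha)\|_s+\epsilon\sup_{\alpha\ne\alpha'}\frac{\|w(\alpha)-w(\alpha')\|_s}{|\alpha-\alpha'|}.
$$

By (T1) and Proposition 6.2, there is $p\ge1$ with the following property. Let $s_0$ be large and let $s_0\le s\le S-p$. If the states are admissible, and if $\epsilon$, $\|w\|^*_{s_0+3p}$ and $\|\dot w\|^*_{s_0+3p}$ are small, then
$$
\begin{aligned}
\|F\|_s^*&\lesssim1+\|w\|^*_{s+p},\\
\|\Psi f\|_s^*&\lesssim\|f\|^*_{s+p}+\|w\|^*_{s+p}\|f\|^*_{s_0+p},\\
\|F(w+\dot w)-F(w)-D_wF\dot w\|_{s_0}^*&\lesssim(\|\dot w\|^*_{s_0+p})^2,\\
\|D_wF\,\Psi f-f\|^*_{s_0}&\lesssim\|F\|^*_{s_0+p}\|\Psi f\|^*_{s_0+p}.
\end{aligned}\tag{7.1}
$$
Also $\|D_wF\,f\|^*_{s_0}\lesssim\|f\|^*_{s_0+p}$ for every variation $f$.

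Fix such an $s_0\ge2q+8$, and put
$$
S=s_0+49p+3,\qquad N_0=\epsilon^{-1/(16p)},\qquad N_{k+1}=N_k^{3/2}.
$$
Let $\Pi_N$ project the components $Y$ and $\xi$ of a variation onto $\mathcal P_N$.

Start from
$$
w^{(0)}=(\alpha-\alpha_0)w_\alpha+\epsilon w_\epsilon\qquad\text{on }\mathscr G_0=I\cap\mathscr D .
$$
Given $w^{(k)}$ on $\mathscr G_k$, let $\kappa^{(k)}(n)$ be the phase of Proposition 5.1 at the state $(\alpha,\epsilon,w^{(k)}(\alpha))$. Define
$$
\mathscr G_{k+1}=\big\{\alpha\in\mathscr G_k:\ |\sin2(n\alpha-\kappa^{(k)}(n))|\ge\gamma(1+2^{-k})n^{-\tau}\ \text{ for all }n\ge1\big\}.
$$
On $\mathscr G_{k+1}$ the state is admissible, and we set
$$
w^{(k+1)}=w^{(k)}-\Pi_{N_k}\Psi F(w^{(k)}).
$$

**Lemma 7.1.** *For small $\epsilon$ and all $k$, the quantities $r_k=\|F(w^{(k)})\|^*_{s_0}$ and $b_k=1+\|w^{(k)}\|_S^*$ satisfy*
$$
r_k\le N_k^{-28p},\qquad b_k\le N_k^{4p+2},\qquad\|w^{(k+1)}-w^{(k)}\|^*_{s_0+3p}\lesssim N_k^{-24p}.
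$$

*Proof.* The choice of $w^{(0)}$ gives $r_0\lesssim\epsilon^2$ and $b_0\lesssim1$, while $N_0^{-28p}=\epsilon^{7/4}$. This proves the first two bounds for $k=0$.

Suppose that they hold for $k$, and that the third bound holds at the earlier steps. Then $\|w^{(k)}\|^*_{s_0+3p}\lesssim\epsilon$, so (7.1) applies. Write $N=N_k$, $F=F(w^{(k)})$ and $\dot w=\Psi F$. Interpolation and (7.1) give
$$
\|\dot w\|^*_{s_0+p}\lesssim\|F\|^*_{s_0+2p}\lesssim N^{2p}r_k+N^{-46p-3}b_k\lesssim N^{-26p},\qquad\|\dot w\|^*_{S-2p}\lesssim b_k .
$$
Consequently
$$
\|\Pi_N\dot w\|^*_{s_0+3p}\lesssim N^{-24p},\qquad b_{k+1}\lesssim N^{2p}b_k,\qquad\|(1-\Pi_N)\dot w\|^*_{s_0+p}\lesssim N^{-46p-3}b_k .
$$

The new residual is the sum of the Taylor remainder, the error in (6.3), and the term $D_wF(1-\Pi_N)\dot w$. Hence
$$
r_{k+1}\lesssim N^{-52p}+N^{-42p-1}.
$$
For small $\epsilon$ a factor $N$ absorbs the constants. We obtain $r_{k+1}\le N^{-42p}=N_{k+1}^{-28p}$ and $b_{k+1}\le N^{6p+3}=N_{k+1}^{4p+2}$. ∎

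On the compact set $\mathscr G=\bigcap_k\mathscr G_k$, the iterates therefore converge to a function $w(\alpha)$ with
$$
F(\alpha,\epsilon,w(\alpha))=0,\qquad\|w-w^{(0)}\|^*_{s_0+3p}\lesssim N_0^{-24p}=\epsilon^{3/2}.\tag{7.2}
$$

### 7.2. The excluded frequencies

**Lemma 7.2.** $|I\setminus\mathscr G|=o(\epsilon)$.

*Proof.* 1. By tameness and Lemma 7.1, $|\kappa^{(k)}(n)|\lesssim\epsilon$, and $\kappa^{(k)}(n)$ has Lipschitz constant $O(1)$ in $\alpha$. Both bounds are uniform in $k$ and $n$. Extend these functions to $I$ with the same bounds.

Let $\mathscr R_{k,n}$ be the set of $\alpha\in I$ with $|\sin2(n\alpha-\kappa^{(k)}(n))|<2\gamma n^{-\tau}$. By Lemma 2.1,
$$
|\sin2(n\alpha-\kappa^{(k)}(n))|\ge\gamma_0n^{-\tau_0}-Cn\epsilon .
$$
So $\mathscr R_{k,n}$ is empty for $n\le n_\epsilon:=c\,\epsilon^{-1/(\tau_0+1)}$, where $c>0$ is a small constant.

For $n>n_\epsilon$, the function $\alpha\mapsto n\alpha-\kappa^{(k)}(n)$ has slopes between $n/2$ and $2n$. Therefore
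$$
|\mathscr R_{k,n}|\lesssim(\epsilon+n^{-1})\,n^{-\tau}.
$$
The same statements hold with $\kappa=0$, which covers $I\setminus\mathscr D$.

2\. Let $k\ge1$ and $\alpha\in\mathscr G_k$. Then $|\kappa^{(k)}(n)-\kappa^{(k-1)}(n)|\lesssim N_{k-1}^{-24p}$. So the inequality defining $\mathscr G_{k+1}$ holds automatically when $n^\tau\le N_{k-1}$.

Thus each $n$ removes parameters at no more than $C\log n$ steps. Since $\tau=\tau_0+2$,
$$
|I\setminus\mathscr G|\lesssim\sum_{n>n_\epsilon}(\epsilon+n^{-1})\,n^{-\tau}\log n=o(\epsilon).\qquad∎
$$

### 7.3. Proofs of the theorems

*Proof of Theorem 1.* For $\alpha\in\mathscr G$, Lemma 4.2 and (7.2) give a periodic solution of (1.1) with frequency $\lambda(\alpha)=\mu(\alpha)^{-1/2}$. Its particle paths are closed. By Lemma 3.1(b), the maps $X$ and $\partial_tX$ are $C^{q+1}$ in all variables.

By Lemma 6.3 and (7.2),
$$
\xi=\epsilon\cos t\,(\nabla^\perp u_0\circ Y_0)+O(\epsilon^{3/2}),\qquad X=Y_0+O(\epsilon).
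$$
Moreover $v\circ X=\lambda\partial_t\xi$ and $B\circ X=X^2-\xi^2+O(\epsilon^2)$. This gives the stated expansions.

Again by Lemma 6.3 and (7.2),
$$
\lambda(\alpha)=\lambda_0+\lambda_1(\alpha-\alpha_0)+\lambda_2\epsilon+e(\alpha),\qquad\lambda_1\ne0,
$$
where $e=O(\epsilon^{3/2})$ has Lipschitz constant $O(\epsilon^{1/2})$. Extend $e$ to $I$ with the same bounds. If $C_1$ was chosen large, the extended Lipschitz map $\lambda$ covers $(\lambda_0-\epsilon,\lambda_0+\epsilon)$. By Lemma 7.2, $|\lambda(I\setminus\mathscr G)|=o(\epsilon)$.

Take $\Lambda_\epsilon=\lambda(\mathscr G)\cap(\lambda_0-\epsilon,\lambda_0+\epsilon)$. ∎

*Proof of Theorem 2.* Let $\mathscr B_\epsilon\subset\mathscr E$ be a measurable hull of the set in the statement, and write $I_\epsilon(\lambda)=(\lambda-\epsilon,\lambda+\epsilon)$. By Theorem 1,
$$
|\mathscr B_\epsilon\cap I_\epsilon(\lambda_0)|/2\epsilon\to0\qquad\text{for every }\lambda_0\in\mathscr E .
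$$
Fubini's theorem and dominated convergence give
$$
\int_{\mathscr B_\epsilon}\frac{|\mathscr E\cap I_\epsilon(\lambda)|}{2\epsilon}\,d\lambda=\int_{\mathscr E}\frac{|\mathscr B_\epsilon\cap I_\epsilon(\lambda_0)|}{2\epsilon}\,d\lambda_0\longrightarrow0 .
$$
By Lebesgue's density theorem, the integrand on the left tends to $1$ in $L^1(\mathscr E)$. Hence $|\mathscr B_\epsilon|\to0$. ∎
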